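\documentclass[12pt]{amsart}
\usepackage{amssymb}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\BA}{\mathbb A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\oZ}{\mathring Z}
\newcommand{\bm}{\mathbf m}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\disj}{\mathrm{disj}}
\newcommand{\RHom}{R\mathcal Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
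\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Verma modules over Kac--Moody algebras via zastava spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every symmetrizable Kac--Moody algebra $\fg$ we embed $U_\hbar(\fg)$ into the equivariant Ext algebra of the IC sheaves of zastava spaces. We identify the costalk at the origin with the universal Verma module, and we express the composition multiplicities of all Verma modules through torus fixed points. The affine and twisted affine actions conjectured by Braverman, Finkelberg and Nakajima follow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The setup}
Braverman, Finkelberg and Nakajima proved that the enveloping algebra of a finite-dimensional simple Lie algebra acts by equivariant Ext classes on the IC sheaves of zastava spaces. They showed that at rational parameters the costalks at fixed points are Verma modules \cite[Theorem~3.1]{BFN}. Their action comes from the derived Satake equivalence. They therefore leave the affine case open \cite[\S7(iii)]{BFN} and state the twisted affine case as a conjecture. We construct the action directly, for all symmetrizable Kac--Moody algebras.

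Let $\fg=\fn_-\oplus\fh\oplus\fn_+$ be such an algebra; it plays the role of $\fg^\vee$ in \cite{BFN}. Let $\alpha_i,h_i$ ($i\in I$) be its simple roots and coroots. Put $a_{ij}=\langle h_i,\alpha_j\rangle$ and $b_{ij}=d_ia_{ij}=b_{ji}$, with positive integers $d_i$. Fix $\rho$ with $\langle h_i,\rho\rangle=1$. Let $\Lambda\supset\Lambda_+$ be the root lattice and its positive cone. We write $\alpha=\sum\alpha(i)\alpha_i$ and $|\alpha|=\sum\alpha(i)$. The algebra $U_\hbar(\fg)$ is generated over $\CC[\hbar]$ by $\fg$, with $XY-YX=\hbar[X,Y]$ and $\deg X=\deg\hbar=2$.

Let $T$ be a torus with $X^*(T)\otimes\CC=\fh$ and $h_i\in X^*(T)$. Put $\TT=T\times\CC^\times$, $\ft=\operatorname{Lie}\TT$ and $S=H^*_\TT(\mathrm{pt})=\Sym(\fh)[\hbar]$. The element of $S$ given by $h\in\fh$ is denoted $[h]$.

Section~\ref{zas} defines the zastava spaces $Z^\alpha$, $\alpha\in\Lambda_+$, and their open parts $\oZ^\alpha$. They form an ind-scheme $Z$ with a unique $\TT$-fixed point $s\colon\{0\}\to Z$. Put $\cF^\alpha=\IC(Z^\alpha)$ and $\cF=\bigoplus\cF^\alpha$.

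For any $\lambda\in\fh^*$ put $x=(\lambda,1)\in\ft$. Let $\TT_x$ be the subtorus generated by $x$, and $\Phi_x$ the hyperbolic restriction to $Z^{\TT_x}$ for some chamber. The complex $\Phi_x\cF^\beta$ is semisimple \cite{Bra}. Let $\mathcal P^\beta_x$ be the sum of its shifted simple summands whose support meets $\oZ^\beta$. For a fixed point $s_\phi\colon\{\phi\}\to Z^{\TT_x}$ put
\[
\Delta_\phi=H^*(s_\phi^!\Phi_x\cF),\qquad \nabla_\phi=H^*(s_\phi^*\Phi_x\cF).
\]
A superscript $\beta$ denotes the contribution of $\cF^\beta$. We write $M(\mu)$, $\delta M(\mu)$ and $L(\mu)$ for the Verma, dual Verma and simple modules.

\subsection{The results}
\begin{Theorem}\label{main}
Let $\fg$ be a symmetrizable Kac--Moody algebra.
\begin{enumerate}
\item There is an injective homomorphism of graded algebras $\iota\colon U_\hbar(\fg)\to\Ext^*_\TT(\cF,\cF)$. It sends elements of weight $-\theta$ into $\prod_\alpha\Ext^*_\TT(\cF^\alpha,\cF^{\alpha+\theta})$. On $\cF^\alpha$ we have $\iota(h)=[h]-\hbar\langle h,\rho+\alpha\rangle$ for $h\in\fh$.
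\item $H^*_\TT(s^!\cF)$ is the universal Verma module $U_\hbar(\fg)\otimes_{U_\hbar(\fh\oplus\fn_+)}S$, where $h$ acts on $S$ by $[h]-\hbar\langle h,\rho\rangle$. In particular,
\[
H^*(s^!\cF^\alpha)\cong\Sym(\fn_-[-2])_{-\alpha}.
\]
\item Let $\lambda\in\fh^*$ be arbitrary and let $\phi\in\oZ^\beta$ be $\TT_x$-fixed. Then
\[
\Delta_\phi\cong M(\lambda-\rho-\beta)\otimes\Delta_\phi^\beta,\qquad
\nabla_\phi\cong\delta M(\lambda-\rho-\beta)\otimes\nabla_\phi^\beta .
\]
The second factors are one-dimensional if $Z^\beta$ is smooth at $\phi$.
\item For all $\lambda\in\fh^*$ and $\beta\in\Lambda_+$,
\[
[M(\lambda-\rho):L(\lambda-\rho-\beta)]=\dim H^*(s^!\mathcal P_x^\beta).
\]
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{affine}
The homomorphism $\iota_\aff$ requested in \cite[\S7(iii)]{BFN} exists and is injective. Conjecture~8.1 of \cite{BFN} on twisted affine zastava holds for the foldings of $A_{2n-1}$, $D_{n+1}$, $E_6$ and $D_4$, which give all the non-simply-laced types.
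\end{Theorem}

The algebras $A_{2n}^{(2)}$ are covered by Theorem~\ref{main}.

\subsection{Earlier work}
The costalk formula in (2) was known in finite type \cite{FFKM,BFGM} and in affine type \cite{BFG}. Braverman constructed an action on \emph{localized} equivariant intersection cohomology in these types \cite{Br}; see also \cite{FGK}. The description of $\fn_-$ by extensions along the boundary goes back to \cite{FFKM,BG}. Away from the imaginary Kac--Kazhdan hyperplanes, the multiplicities in (4) are the subject of the Kazhdan--Lusztig type theorems of \cite{KT1,KT2,Fi}. For the affine critical level see \cite{AF}. We know of no earlier formula valid on the imaginary hyperplanes in indefinite type.

Our model of $Z^\alpha$ follows the Coulomb branch constructions of \cite{BFN2,NW} and the treatment of defects in \cite{MW1,MW2}. We borrow the lifting argument by weights from \cite{BBFGK}, and the idea of cutting the central fibre by the boundary from \cite{BFG}. Viewing a commutator as a class on the diagonal is a familiar device from vertex algebras.

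\subsection{Plan and scope}
Section~\ref{act} defines ``local operators'' and shows that they are closed under commutators. Section~\ref{cost} shows that they generate the costalk and are exactly the root vectors of $\fg$. Section~\ref{stand} proves (3) and (4). Sections~\ref{aff} and~\ref{tw} prove Theorem~\ref{affine}.

We do not evaluate (4) combinatorially on the imaginary hyperplanes, and we do not treat $\mathcal W$-algebras. In finite type we do not reprove the statement of \cite{BFN} that the centre acts on $\cF$ through $S$.

\subsection{Conventions}
Weights of complexes refer to mixed Hodge modules \cite{Sa}. We use three standard facts.
\begin{itemize}
\item[(S1)] If $\RHom(\cG,\cG')\in D^{\ge m}$, then $\Ext^k_\TT(\cG,\cG')=0$ for $k<m$. Moreover $\Ext^m_\TT=\Ext^m$, and this group is the space of sections of a sheaf.
\item[(S2)] If $\cG$ is simple perverse and $a$ is a finite map whose image does not contain the support of $\cG$, then $a^!\cG\in{}^pD^{\ge1}$ and $a^*\cG\in{}^pD^{\le-1}$.
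\item[(S3)] Suppose $\CC^\times$ contracts an affine variety to its fixed locus, with inclusion $k$ and retraction $r$. Then $k^!\cong r_!$ and $k^*\cong r_*$ on equivariant complexes, so these functors preserve purity.
\end{itemize}

\section{Zastava spaces}\label{zas}

\subsection{Definition}
Take an index set with $\alpha(i)$ elements of colour $i$, and variables $w_p,u_p$ for each index $p$. Put $w_{pq}=w_p-w_q$, and let $\cO_{pq}$ be the local ring of $\CC[w]$ at $(w_{pq})$. We write $d_p,a_{pq},b_{pq}$ for the values on the colours.

Let $A^\alpha$ be the ring of all $g\in\CC[w][w_{pq}^{-1}][u]$ that are invariant under colour-preserving permutations and satisfy, for every ordered pair $p\ne q$,
\begin{itemize}
\item[(a)] $g\in\cO_{pq}[\,u_p+u_q,\ w_{pq}u_p,\ u_r\ (r\ne p,q)\,]$ if $p,q$ have the same colour;
\item[(b)] $g\in\cO_{pq}[\,w_{pq}^{a_{pq}}u_p,\ u_r\ (r\ne p)\,]$ otherwise.
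\end{itemize}
Put $Z^\alpha=\operatorname{Spec}A^\alpha$. The torus $\TT$ acts with weight $\hbar$ on $w_p$, and with weight $\hbar-[h_i]$ on $u_p$ of colour $i$. The line $C=\BA^1$ acts by translating all $w_p$.

The $w_p$ define a map $\pi\colon Z^\alpha\to\BA^\alpha$ to the space of coloured divisors on $C$. Put $\fF^\alpha=\pi^{-1}(\alpha\cdot0)$. Define polynomials $Q_i,R_i$ in $z$ by
\[
Q_i=\prod(z-w_p),\qquad R_i/Q_i=\sum u_p/(z-w_p),
\]
with $p$ of colour $i$. Their coefficients lie in $A^\alpha$, and $Z^{n\alpha_i}=\{(Q_i,R_i)\}=\BA^{2n}$.

\subsection{Generators}
For $k\ge1$ put $J_{ik}=[\frac{k-1}{d_i},\frac k{d_i}]$. Put $n_{ik,jl}=b_{ij}\cdot\mathrm{length}(J_{ik}\cap J_{jl})$, which is an integer. A \emph{shape} is an array $\bm=(m_{ik})$ of nonnegative integers, weakly decreasing in $k$ and eventually zero. Let $\Gamma$ run over the collections of sets $\Gamma_{ik}$ of $m_{ik}$ indices of colour $i$. Order $I$. For a polynomial $f$ that is symmetric in each group of variables $w_{\Gamma_{ik}}$, put
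\[
E_\bm(f)=\sum_\Gamma f(w_\Gamma)\prod_{i,k}\Big(\prod_{p\in\Gamma_{ik}}u_p\prod_{\{p,q\}\subset\Gamma_{ik}}w_{pq}^2\Big)
\prod_{i<j}\prod_{k,l}\prod_{\substack{p\in\Gamma_{ik}\\ q\in\Gamma_{jl}}}w_{pq}^{n_{ik,jl}}.
\]
When all $d_i=1$, these are sums of products of the fundamental monopole operators of \cite{MW1}, up to signs and a rescaling of the $u_p$.

\begin{Lemma}\label{gen}
The $E_\bm(f)$ lie in $A^\alpha$ and span it over $\CC[\BA^\alpha]$. The algebra $A^\alpha$ is finitely generated, and it is free over $\CC[\BA^\alpha]$.
\end{Lemma}

\begin{proof}
Condition (b) holds because $\sum_l n_{ik,jl}=a_{ij}$. For (a), a set $\Gamma_{ik}$ containing both $p$ and $q$ contributes $w_{pq}^2u_pu_q$. If it contains exactly one of them, add the two terms that differ by exchanging $p$ and $q$ in $\Gamma_{ik}$, and use
\[
G(w_p)u_p+G(w_q)u_q=G(w_q)(u_p+u_q)+\tfrac{G(w_p)-G(w_q)}{w_{pq}}\,w_{pq}u_p .
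\]
Doing this for each such $k$ in turn gives (a).

Compare monomials $u^\nu$ by the dominance order in each colour. For dominant $\nu$ put
\[
c_\nu=\prod_{\{p,q\}}w_{pq}^{\,b_{pq}\min(\nu_p/d_p,\;\nu_q/d_q)}.
\]
Let $u^\nu$ be maximal in some $g\in A^\alpha$. We claim that its coefficient lies in $c_\nu\CC[w]^{\mathrm{Stab}(\nu)}$. For pairs of different colours this is (b). Let $p,q$ have the same colour. Consider the part of $g$ with the same exponents as $u^\nu$ outside $p,q$ and the same total degree. By maximality it is divisible by $(u_pu_q)^m$, where $m=\min(\nu_p,\nu_q)$. The elements $w_{pq}u_p$ and $w_{pq}u_q$ are non-associate primes of the factorial ring in (a). So this part is divisible there by $(w_{pq}^2u_pu_q)^m$, which proves the claim.

Conversely, let $\bm$ be the transpose of $\nu$. The maximal terms of $E_\bm(f)$ come from nested $\Gamma$, and the coefficient of $u^\nu$ is $c_\nu f(w_\Gamma)$. These coefficients span $c_\nu\CC[w]^{\mathrm{Stab}(\nu)}$ over $\CC[\BA^\alpha]$. Induction on $\nu$ gives spanning and freeness.

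Finally, $n_{ik,jl}=0$ unless $J_{ik}$ and $J_{jl}$ lie in the same interval $[N,N+1]$. Hence the shapes with $m_{ik}=0$ for $k>d_i$ suffice to generate. Each of these finitely many shapes contributes a finite $\CC[\BA^\alpha]$-module.
\end{proof}

Let $F_\beta=E_\bm(1)$, where $m_{ik}=\beta(i)$ for $k\le d_i$ and $m_{ik}=0$ otherwise. This function is defined on every $Z^\alpha$ and is zero unless $\alpha\ge\beta$. On $Z^\alpha$,
\[
F_\alpha=\prod_pu_p^{d_p}\prod_{\{p,q\}}w_{pq}^{b_{pq}}.
\]
Put $\partial Z^\alpha=\{F_\alpha=0\}$ and $\oZ^\alpha=Z^\alpha\setminus\partial Z^\alpha$.

\begin{Proposition}\label{basic}
\begin{enumerate}
\item $Z^\alpha$ is irreducible and normal of dimension $2|\alpha|$. Suitable cocharacters of $T$ and of $\TT$ contract it to $\BA^\alpha$ and to a point $0$ respectively.
\item The coordinates identify $Z^{\alpha+\beta}\times_{\BA^{\alpha+\beta}}(\BA^\alpha\times\BA^\beta)_\disj$ with $(Z^\alpha\times Z^\beta)_\disj$ (factorization).
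\item Setting the new $u_p$ equal to zero defines a finite map $Z^\alpha\times\BA^\theta\to Z^{\alpha+\theta}$, written $(\phi,D)\mapsto\phi+D$. The map $(\phi,D)\mapsto(\phi+D,D)$ is a closed embedding.
\item $\partial Z^\alpha$ is the union over $i$ of the images of $Z^{\alpha-\alpha_i}\times C$.
\item The formulas
\[
\{w_p,w_q\}=0,\quad \{w_p,u_q\}=\frac{\delta_{pq}u_p}{d_p},\quad
\{u_p,u_q\}=\frac{b_{pq}}{d_pd_q}\frac{u_pu_q}{w_{pq}}
\]
define a Poisson bracket on $A^\alpha$. The maps in (3) are Poisson for the zero bracket on $\BA^\theta$. The action of $T$ is Hamiltonian, and $\{g,F_\alpha\}=F_\alpha\sum_p\partial g/\partial w_p$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Parts (1) and (2) follow from the definition and Lemma~\ref{gen}, since the conditions are imposed pair by pair. Part (3) holds because the substitution sends $E_\bm(f)$ to $E_\bm(f)$.

For (4), $F_\alpha$ vanishes on these images. Conversely, a function $g$ vanishing on them is divisible by every $u_p$. For $N\ge\max d_i$, the quotient $g^N/F_\alpha$ satisfies (a) by the factoriality argument above. It satisfies (b) because $b_{pq}=d_pa_{pq}$.

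For (5), the ring in (b) is closed under the bracket because $\{w_{pq}^{a_{pq}}u_p,u_q\}=0$. The invariants of the transposition $(p\,q)$ in the ring in (a) are closed under it because
\[
\{u_p+u_q,\ w_pu_p+w_qu_q\}=-(u_p+u_q)^2/d_p
\]
and the other brackets of generators visibly lie in that ring. The remaining assertions are immediate from the formulas. The Hamiltonians for $T$ are the sums of the $w_p$ of one colour.
\end{proof}

We write $a_\theta\colon Z^\alpha\times C\to Z^{\alpha+\theta}$ for $(\phi,z)\mapsto\phi+\theta\cdot z$. Setting $z=0$ gives the embeddings that define $Z$. They preserve the functions $F_\beta$ and $R_i/Q_i$. By (4), $\fF^\alpha\cap\partial Z^\alpha=\bigcup_i\fF^{\alpha-\alpha_i}$. So every point of $\fF^\alpha$ lies in $\oZ^\beta$ for a unique $\beta$.

\subsection{The central fibre}
\begin{Lemma}\label{half}
\begin{enumerate}
\item Every closed Poisson subvariety $Y\subset Z^\alpha$ satisfies $2\dim(Y\cap\fF^\alpha)\le\dim Y$.
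\item For $\alpha\ne0$, the subset of $\fF^\alpha$ where all $R_i$ vanish has dimension less than $|\alpha|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on $|\alpha|$. Every component of a closed $T$-stable subset $X\subset\fF^\alpha$ contains $0$. Cutting by $F_\alpha$ therefore gives
\[
\dim X\le1+\max_i\dim(X\cap\fF^{\alpha-\alpha_i}).
\]
This proves (2), which is clear when $|\alpha|=1$.

In (1) we may assume $Y$ irreducible. It is $T$-stable, and the varieties $Y_i=Y\cap Z^{\alpha-\alpha_i}$ are Poisson. If $Y\subset\partial Z^\alpha$, then $Y\cap\fF^\alpha\subset\bigcup Y_i$ and induction applies. Otherwise $Y$ is translation invariant, by the last formula of Proposition~\ref{basic}(5). Then $a_{\alpha_i}^{-1}(Y)\cong Y_i\times C$ is finite over $Y\cap\partial Z^\alpha$. Hence $\dim Y_i\le\dim Y-2$, and the displayed inequality finishes the proof.
\end{proof}

\section{Construction of the action}\label{act}

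By (S3) the stalk and costalk of $\cF^\alpha$ at $0$ are pure. Hence $H^*_\TT(s^!\cF^\alpha)$ and $H^*_\TT(s^*\cF^\alpha)=H^*_\TT(Z^\alpha,\cF^\alpha)$ are mutually dual free $S$-modules. By localization they become the same space $V^\alpha$ over the fraction field of $S$. Put $V=\bigoplus V^\alpha$, and let $v_0\in V^0$ be the unit.

\subsection{Local operators}
For $\beta_1,\dots,\beta_n\in\Lambda$ consider $Z^{\beta_1+\dots+\beta_n}\times C^n$, taken to be empty if the sum is not in $\Lambda_+$. When $\beta'_k\ge\beta_k$ for all $k$, embed it into the space for $(\beta_k')$ by adding $\sum(\beta'_k-\beta_k)z_k$. Let $\cZ_n$ be the union, and let
\[
\cF^{\beta_1,\dots,\beta_n}=\cF^{\beta_1+\dots+\beta_n}\boxtimes\CC_{C^n}
\]
be the corresponding complex on it. For $n=1$ we write $\cF_C^\alpha$. The fibre of $\cZ_1$ over $0$ is $Z$. Let $U\subset Z^\alpha\times C$ be the open set $\{z\notin\pi(\phi)\}$. Call $\theta\in\Lambda$ \emph{mixed} if neither $\theta$ nor $-\theta$ lies in $\Lambda_+$.

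\begin{Lemma}\label{low}
\begin{enumerate}
\item If $\theta\ne0$, then $\RHom(\cF_C^\alpha,\cF_C^{\alpha+\theta})\in D^{\ge2}$.
\item If $\theta$ is mixed, then $\Ext^2_\TT(\cF_C^\alpha,\cF_C^{\alpha+\theta})=0$.
\item A class in $\Ext^2_\TT(\cF_C^\alpha,\cF_C^\alpha)$ that restricts on $U$ to a scalar $c\in\ft^*$ lies in $c+\CC\hbar$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For $\theta>0$, the $!$-restriction of $\cF_C^{\alpha+\theta}[1]$ to $Z^\alpha\times C$ is $a_\theta^!\cF^{\alpha+\theta}[-1]$. It lies in ${}^pD^{\ge2}$ by (S2). The case $\theta<0$ is dual. For mixed $\theta$ neither support contains the other, as the multiplicity of $z$ in $\pi$ shows. Apply (S2) to their intersection.

Let $D$ be the complement of $U$. The projection $p\colon D\to Z^\alpha$ is finite. For $\mathcal K\in{}^pD^{\ge0}(D)$ we have
\[
\Hom(\cF^\alpha\boxtimes\CC_C,\mathcal K)=\Hom(\cF^\alpha,{}^pH^0p_*\mathcal K).
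\]
Since $\cF^\alpha$ is simple, \emph{such a morphism is determined by its restriction over any dense open subset of $Z^\alpha$}.

(2) The two supports meet inside $D$, so this applies to the $!$-restriction $\mathcal K$ of $\cF_C^{\alpha+\theta}[2]$. Choose $j$ with $\theta(j)<0$. On the support of $\cF_C^{\alpha+\theta}$, the function $R_j/Q_j$ has fewer than $\alpha(j)$ poles. So $\mathcal K$ vanishes over the generic point of $Z^\alpha$.

(3) After subtracting $c$, the class comes from a class with supports in $D$. Over the generic point of $Z^\alpha$, such classes are combinations of the classes of the divisors $\{Q_j(z)=0\}$. By the italicized statement the same holds globally. The equivariant class of $\{Q_j(z)=0\}$ is $\alpha(j)\hbar$.
\end{proof}

Let $(\cZ_1\times Z^\eta)_\disj$ be the locus where the divisor of the second component avoids both $z$ and the divisor of the first. Factorization maps it \'etale to $\cZ_1$, and $\cF_C^{\alpha+\eta}$ pulls back to $\cF_C^\alpha\boxtimes\cF^\eta$.

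A \emph{local operator} of degree $\theta\ne0$ is a family $\xi^\alpha\in\Ext^2_\TT(\cF_C^\alpha,\cF_C^{\alpha+\theta})$ such that $\xi^{\alpha+\eta}$ pulls back to $\xi^\alpha\boxtimes1$ for all $\alpha,\eta$. Let $\fP_\theta$ be the space of these. It is zero for mixed $\theta$, and Verdier duality identifies $\fP_{-\theta}$ with $\fP_\theta$. Let $\fP_0$ be the space of all families of scalars $c^\alpha\in\ft^*$.

\begin{Lemma}\label{ext}
For $\theta>0$ and every $\alpha\in\Lambda_+$, there are isomorphisms
\[
\fP_\theta\cong\Hom(\cF^\alpha\boxtimes\CC_C,\ a_\theta^!\cF^{\alpha+\theta})\cong H^2(s^!\cF^\theta).
\]
\end{Lemma}

\begin{proof}
By adjunction, $\xi^\alpha$ is a morphism from the simple perverse sheaf $\cF^\alpha\boxtimes\CC_C[1]$ to $\mathcal H={}^pH^1a_\theta^!\cF^{\alpha+\theta}$. So it is determined on $U$. By factorization and translation invariance,
\begin{equation}\label{onU}
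\mathcal H|_U=(\cF^\alpha\boxtimes\CC_C[1])|_U\otimes H^2(s^!\cF^\theta).
\end{equation}
If $\cF^{\alpha+\theta}$ has weight $n$, then $\mathcal H$ has weights $\ge n+1$. The sheaf \eqref{onU} is pure of weight $n+1$, because $s^!\cF^\theta$ is pure. So the semisimple subobject $W_{n+1}\mathcal H$ contains the intermediate extension of \eqref{onU}. Thus every element of $H^2(s^!\cF^\theta)$ gives a unique $\xi^\alpha$. Locality can be checked on a dense open set, where it is clear.
\end{proof}

Restricting to $z=0$, we regard $\fP_\theta$ as a space of classes in $\Ext^2_\TT(\cF,\cF)$. It acts faithfully on $V$. For $\theta>0$ this holds because $\xi\mapsto\xi v_0$ is the isomorphism of Lemma~\ref{ext} onto $H^2_\TT(s^!\cF^\theta)$. For $\theta<0$ it follows by duality, and for $\theta=0$ it is clear.

\subsection{Commutators}
\begin{Proposition}\label{comm}
For nonzero $\theta,\theta'$ we have $[\fP_\theta,\fP_{\theta'}]\subset\hbar\,\fP_{\theta+\theta'}$ in $\Ext^*_\TT(\cF,\cF)$.
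\end{Proposition}

\begin{proof}
Let $\xi\in\fP_\theta$ act on $\cZ_2$ at the point $z_1$, and let $\xi'\in\fP_{\theta'}$ act at $z_2$. Their commutator is a class
\[
\kappa\in\Ext^4_\TT(\cF^{\alpha,0},\cF^{\alpha+\theta,\theta'}).
\]
Near a point with $z_1\ne z_2$, factorization identifies $\cZ_2$ \'etale locally with $\cZ_1\times\cZ_1$. By locality the two operators become $\xi\boxtimes1$ and $1\boxtimes\xi'$, which commute. By Lemma~\ref{low}(1) and the K\"unneth formula, the relevant $\RHom$ lies in $D^{\ge4}$ there. By (S1), off the diagonal $\kappa=0$ and $\Ext^3_\TT=0$.

Hence $\kappa$ is the Gysin image of a unique class on the diagonal,
\[
c^\alpha\in\Ext^2_\TT(\cF_C^\alpha,\cF_C^{\alpha+\theta+\theta'}).
\]
Its restriction to $z_1=z_2=0$ is $\hbar\,c^\alpha|_{z=0}$, since the normal bundle of the diagonal has weight $\hbar$.

The same uniqueness holds on $(\cZ_2\times Z^\eta)_\disj$, where $\kappa$ pulls back to $\kappa\boxtimes1$. So $c^{\alpha+\eta}$ pulls back to $c^\alpha\boxtimes1$. If $\theta+\theta'\ne0$, this says that $c$ is local. If $\theta+\theta'=0$, it says that $c^\alpha|_U=c^0\in\ft^*$, and Lemma~\ref{low}(3) applies.
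\end{proof}

\subsection{The Chevalley relations}
The space $\fP_{\alpha_i}$ is a line, since $Z^{\alpha_i}=\BA^2$. Let $f_i$ be the generator for which $f_i^0$ is the Gysin class. Let $e_i\in\fP_{-\alpha_i}$ be minus its Verdier dual. Wherever both supports are smooth, $f_i$ is the Gysin map and $-e_i$ is restriction, because this is true generically. In particular $e_i\colon V^{\alpha+\alpha_i}\to V^\alpha$ is nonzero: it is nonzero on the lowest-degree part of $H^*_\TT(Z^{\alpha+\alpha_i},\cF^{\alpha+\alpha_i})$. Define $\iota(h)$ for $h\in\fh$ as in Theorem~\ref{main}(1).

\begin{Lemma}\label{chev}
$[e_i,f_j]=\delta_{ij}\,\hbar\,\iota(h_i)$.
\end{Lemma}

\begin{proof}
For $i\ne j$ the degree $\alpha_j-\alpha_i$ is mixed, so the commutator vanishes. For $i=j$, the difference of the two sides is a scalar $\gamma(\alpha)\in S$ on $\cF^\alpha$. The proof of Proposition~\ref{comm} shows that $\gamma(\alpha)-\gamma(0)\in\CC\hbar^2$.

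The linear subspace $Z^{n\alpha_i}\subset Z^{(n+1)\alpha_i}$ is cut out by $Q_i(0)$ and $R_i(0)$. Their weights are $(n+1)\hbar$ and $(n+1)\hbar-[h_i]$. So on $\cF^{n\alpha_i}$,
\[
e_if_i=(n+1)\hbar\,([h_i]-(n+1)\hbar).
\]
This gives $\gamma(n\alpha_i)=0$.

Let $j\ne i$. Then $[[e_i,f_i],e_j]=[[e_i,e_j],f_i]\in\CC\hbar^2e_j$ by Proposition~\ref{comm}. Since $e_j$ is nonzero on each $V^{\alpha+\alpha_j}$, the difference $\gamma(\alpha+\alpha_j)-\gamma(\alpha)$ is independent of $\alpha$. It remains to compute $\gamma(\alpha_j)$.

The open set $\{u_j\ne0\}\subset Z^{\alpha_i+\alpha_j}$ is smooth, with coordinates $w_i$, $w_j$, $u_j^{\pm1}$ and $\tilde u_i=(w_i-w_j)^{a_{ij}}u_i$. In it $Z^{\alpha_j}$ is given by $w_i=\tilde u_i=0$. Hence $e_if_i=\hbar([h_i]-\hbar-a_{ij}\hbar)$ in the ring $H^*_\TT(\oZ^{\alpha_j})=S/(\hbar-[h_j])$. As $\hbar^2\ne0$ in this ring, $\gamma(\alpha_j)=0$.
\end{proof}

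Let $\tilde\fg=\tilde\fn_-\oplus\fh\oplus\tilde\fn_+$ be the Lie algebra defined by the Chevalley relations alone. Thus $\fg=\tilde\fg/\mathfrak r$, where $\mathfrak r$ is the largest ideal meeting $\fh$ trivially. By Lemma~\ref{chev}, the operators $\hbar^{-1}e_i$, $\hbar^{-1}f_i$ and $\hbar^{-1}\iota(h)$ define an action of $\tilde\fg$ on $V$.

By Proposition~\ref{comm} and faithfulness, each $X\in\tilde\fg$ of weight $-\theta$ acts as $\hbar^{-1}\iota(X)$ for a unique $\iota(X)\in\fP_\theta$. Moreover
\begin{equation}\label{rel}
[\iota(X),\iota(Y)]=\hbar\,\iota([X,Y])\quad\text{in }\Ext^*_\TT(\cF,\cF).
\end{equation}
Indeed, for $X,Y$ of nonzero weight, both sides lie in one space $\hbar\fP_\theta$ and agree on $V$. If $X$ or $Y$ lies in $\fh$, the relation is clear.

\section{The costalk at $0$}\label{cost}

\subsection{The boundary}
Lemma~\ref{ext} gives a tautological morphism
\[
\epsilon\colon\bigoplus_{0<\theta\le\alpha}\fP_\theta\otimes a_{\theta*}(\cF^{\alpha-\theta}\boxtimes\CC_C)\longrightarrow\cF^\alpha .
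\]

\begin{Proposition}\label{bdry}
Suppose a cocharacter of $\TT$ contracts $Z^\alpha$ to a fixed locus contained in $\partial Z^\alpha$. Let $r$ be the retraction. Then $r_!\epsilon$ is a split epimorphism.
\end{Proposition}

\begin{proof}
Let $j\colon\oZ^\alpha\to Z^\alpha$ be the affine open embedding, and $i$ the embedding of the boundary. Let $n$ be the weight of $\cF^\alpha$. The perverse sheaf $B=j_*j^*\cF^\alpha/\cF^\alpha=i^!\cF^\alpha[1]$ has weights $\ge n+1$. Put $K^\alpha=W_{n+1}B$.

Let $k$ be the inclusion of the fixed locus. Then $k^!B[-1]=k^!\cF^\alpha$ is pure of weight $n$ by (S3), while $k^!(B/K^\alpha)[-1]$ has weights $>n$. The morphism between them therefore vanishes. So $r_!K^\alpha[-1]\to r_!\cF^\alpha$ is a split epimorphism. It suffices to factor $K^\alpha[-1]\to\cF^\alpha$ through $\epsilon$.

Let $P$ be a simple summand of the perverse sheaf $K^\alpha$, with support $Y$. We show by induction on $|\alpha|$ that $Y$ is the image of some $a_\theta$.

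Suppose first that $\pi(Y)$ is not contained in the main diagonal of $\BA^\alpha$. Then $Y$ meets a chart $(Z^\beta\times Z^\gamma)_\disj$ with $\beta,\gamma\ne0$. By the K\"unneth formula, $K^\alpha$ pulls back to $K^\beta\boxtimes\cF^\gamma\oplus\cF^\beta\boxtimes K^\gamma$. The claim follows by induction.

Now suppose that $\pi(Y)$ lies in the main diagonal. Embed $Z^\alpha$ in an affine space and extend a Hamiltonian vector field to it. The local analytic flow preserves $Z^\alpha$ and $\partial Z^\alpha$. So it preserves the singular support of $j_*j^*\cF^\alpha$, and each of its components. One component is the conormal variety of $Y$. Hence $Y$ is Poisson, and so is
\[
Y\cap\fF^\alpha=\bigcup_l(Y\cap Z^{\alpha-\alpha_l}).
\]
By Lemma~\ref{half}(1) this variety has dimension zero. It is $T$-stable, so it equals $\{0\}$. Since $Y$ is translation invariant, it is the line $a_\alpha(C)$. This proves the claim.

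The map $a_\theta$ is finite and birational onto $Y$. So $P=a_{\theta*}P'$ with $P'$ simple of full support. The inclusion $P\to B$ gives an embedding of $P'$ into ${}^pH^1a_\theta^!\cF^\alpha$. By \eqref{onU}, $P'\cong\cF^{\alpha-\theta}\boxtimes\CC_C[1]$. By Lemma~\ref{ext}, the embedding comes from an element of $\fP_\theta$.
\end{proof}

Take a cocharacter contracting $Z^\alpha$ to $0$. The proposition and the graded Nakayama lemma give, for $\alpha\ne0$,
\begin{equation}\label{costgen}
H^*_\TT(s^!\cF^\alpha)=\sum_{0<\theta\le\alpha}\fP_\theta\cdot H^*_\TT(s^!\cF^{\alpha-\theta}).
\end{equation}

\subsection{Generation by simple roots}
Put $N^\alpha=H^*_c(\fF^\alpha,\cF^\alpha)$. Restricting $\epsilon$ to $\fF^\alpha$, each $\xi\in\fP_\theta$ with $\theta>0$ gives a map $\bar\xi\colon N^{\alpha-\theta}\to N^\alpha$ of degree zero. Proposition~\ref{bdry} with $r=\pi$ shows that the images of these maps span $N^\alpha$.

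By induction, $N^\alpha$ is concentrated in degree $0$. Thus $H^*_{c,\TT}(\fF^\alpha,\cF^\alpha)=N^\alpha\otimes S$. By localization, $N^\alpha$ is a $\CC$-form of $V^\alpha$. The class $\xi|_{z=0}$ is the composite of $\epsilon$ with the Gysin map of $\{0\}\subset C$. So $\bar\xi=\hbar^{-1}\xi$ on $V$.

\begin{Lemma}\label{dec}
If $|\alpha|\ge2$, then $N^\alpha$ is spanned by the $\bar\xi N^{\alpha-\theta}$ with $\xi\in\fP_\theta$ and $0<\theta<\alpha$.
\end{Lemma}

\begin{proof}
If $\alpha=n\alpha_i$, then $Z^\alpha$ is smooth and $\fP_\alpha=0$. So assume that $\alpha$ involves at least two colours.

The closure $Y_k$ of the support of $\mathcal H^{-k}(\cF^\alpha)$ is preserved by local Hamiltonian flows, hence is Poisson. For $k<2|\alpha|$ we have $\dim Y_k<k$. So Lemma~\ref{half}(1) gives $2\dim(Y_k\cap\fF^\alpha)<k$. It also gives $\dim\fF^\alpha\le|\alpha|$. Hence for locally closed $X\subset\fF^\alpha$,
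\[
H_c^{>0}(X,\cF^\alpha)=0,\qquad\text{and}\qquad H^0_c(X,\cF^\alpha)=0\ \text{ if }\dim X<|\alpha|.
\]
Put $X_i=\fF^\alpha\cap\{R_i\ne0\}$. By Lemma~\ref{half}(2) and the Mayer--Vietoris sequence, the images of the spaces $H^0_c(X_i,\cF^\alpha)$ span $N^\alpha$.

Choose a cocharacter of $T$ that fixes the $u_p$ of colour $i$ and contracts the others. It contracts $F_\alpha$, so Proposition~\ref{bdry} applies. The set $X_i$ is a union of fibres of the retraction. By base change, $\epsilon$ is surjective on $H^0_c(X_i,-)$. The summand with $\theta=\alpha$ is supported on the line $a_\alpha(C)$, which misses $X_i$.
\end{proof}

\begin{Proposition}\label{all}
For every $\alpha>0$ we have $N^\alpha\subset U(\tilde\fn_-)v_0$ and $\fP_\alpha\subset\iota(\tilde\fn_-)$.
\end{Proposition}

\begin{proof}
Both assertions hold for simple roots. Let $|\alpha|\ge2$, and assume both in smaller degrees. The first then follows from Lemma~\ref{dec}.

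Verdier duality gives a nondegenerate form on each $V^\beta$ for which $f_i$ is adjoint to $-e_i$. So for $0<\beta\le\alpha$, no nonzero vector of $V^\beta$ is killed by all $e_i$. In degrees $\le\alpha$, therefore, $V$ coincides with the simple $\tilde\fg$-module of generic highest weight. This is the generic Verma module of $\fg$, which is simple by \cite{KK}.

Let $\xi\in\fP_\alpha$. Then $\bar\xi v_0=Xv_0$ for a unique $X\in U(\fn_-)$ with complex coefficients. By Proposition~\ref{comm} and induction, $\hbar^{-1}e_i\,\bar\xi v_0=Y_iv_0$ for some $Y_i\in\fn_-$. The eigenvalue of $h_i$ on $v_0$ is transcendental. Hence $[e_i,X]=Y_i$ in $U(\fg)$.

Suppose $X$ has PBW degree at least $2$. Then its symbol $X'\in\Sym(\fn_-)\subset\Sym(\fg)$ is $\ad\fn_+$-invariant. For $e\in\fg_\beta$ with $\beta>0$, the component of $\ad(e)X'$ in $\fh\cdot\Sym(\fn_-)$ is $h_\beta\,\partial_eX'$. Here $h_\beta\ne0$ is dual to $\beta$, and $\partial_e$ is contraction with $e$ by the invariant form. So all partial derivatives of $X'$ vanish, a contradiction.

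Thus $X\in\fn_-$. For a lift $\tilde X\in\tilde\fn_-$ we get $\xi v_0=\iota(\tilde X)v_0$, and hence $\xi=\iota(\tilde X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(1,2)}
We have shown that $V$ is the generic Verma module of $\fg$. So $\mathfrak r$ acts on it by zero, and $\iota(\mathfrak r)=0$ by faithfulness. By \eqref{rel}, $\iota$ defines a homomorphism on $U_\hbar(\fg)$. It identifies $\fg_{-\theta}$ with $\fP_\theta$ for $\theta\ne0$.

By \eqref{costgen}, the universal Verma module maps onto $H^*_\TT(s^!\cF)$. It is free over $S$ and the map is generically bijective, so the map is an isomorphism. This proves (2). Injectivity in (1) follows from the first statement below. The second is needed in Sections~\ref{aff} and~\ref{tw}.

\begin{Lemma}\label{faith}
$U(\fg)$ acts faithfully on the Verma module with generic highest weight. If $\fg$ is affine with scaling element $\mathsf d$, the same holds for a highest weight that is generic in a hyperplane $\mathsf d=\mathrm{const}$.
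\end{Lemma}

\begin{proof}
Let $J$ be the annihilator. In the first case $\gr J$ is an $\ad\fg$-stable subspace of the ideal $(\fn_+)\subset\Sym(\fg)$. Suppose $0\ne g\in\gr J$ vanishes to the least possible order $k\ge1$ along this ideal. Let $\beta>0$ have least height among the roots occurring in the order $k$ part $g_k$. For $f\in\fg_{-\beta}$, the order $k-1$ part of $\ad(f)g$ is $\pm h_\beta\,\partial_fg_k$. This is nonzero for some $f$, a contradiction.

In the second case $\gr J\subset(\fn_+,\mathsf d)$. Suppose some $g\in\gr J$ has nonzero image $\bar g$ modulo $\fn_+$. Choose $g$ so that $\bar g$ is divisible by the least possible power of $\mathsf d$. Take a positive real root $\beta$ of very large height and $0\ne f\in\fg_{-\beta}$. The coefficient of the new variable $f$ in $\ad(f)g$, modulo $\fn_+$, is the derivative of $\bar g$ in the direction $\beta\in\fh^*$. Since $\beta(\mathsf d)\ne0$, the power of $\mathsf d$ drops, a contradiction. So $\gr J\subset(\fn_+)$, and the first case applies.
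\end{proof}

\section{Standard and costandard modules}\label{stand}

We recall the formalism of \cite[\S2]{BFN}. Write $\Phi_x\cF=\bigoplus_PP\otimes L_P$, where $P$ runs over simple perverse sheaves and the $L_P$ are graded vector spaces. Specializing $\iota$ at $x$ gives a homomorphism $U(\fg)\to\Ext^*(\Phi_x\cF,\Phi_x\cF)$. Its $\Hom(P,P)$ components make each $L_P$ a $\fg$-module. By localization, $\Delta_\phi$ and $\nabla_\phi$ are the specializations at $x$ of the $\TT_x$-equivariant costalk and stalk of $\cF$ at $\phi$. Since $\hbar(x)\ne0$, all fixed points lie in central fibres.

\subsection{Proof of Theorem~\ref{main}(3)}
Let $b\colon Z^\beta\to Z^{\beta+\eta}$ be the embedding. The PBW monomials $X_1\cdots X_k$ of weight $-\eta$ in $\fn_-$ define a morphism
\begin{equation}\label{pbw}
\bigoplus\cF^\beta[-2k]\longrightarrow b^!\cF^{\beta+\eta}.
\end{equation}
We claim that it is an isomorphism over $\oZ^\beta$. Over the open set $\{0\notin\pi\}$ this follows from locality and Theorem~\ref{main}(2).

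Consider the vector field $F_\beta^{-1}\{\,\cdot\,,F_\beta\}$ on $\{F_\beta\ne0\}\subset Z^{\beta+\eta}$. It preserves $\oZ^\beta$ and restricts to translation there. Its local flow preserves the IC sheaf. So the cohomology sheaves of both sides of \eqref{pbw}, and of its cone, are locally constant along translation orbits in $\oZ^\beta$. Every orbit meets $\{0\notin\pi\}$, so the cone vanishes.

Now let $\phi\in\oZ^\beta$ be fixed. It lies in $Z^\alpha$ only when $\alpha\ge\beta$. So $\Delta_\phi^\beta$ is killed by $\fn_+$, and it has weight $\lambda-\rho-\beta$. By \eqref{pbw}, it generates $\Delta_\phi$ freely over $U(\fn_-)$. This proves the formula for $\Delta_\phi$. The formula for $\nabla_\phi$ is its Verdier dual. At a smooth point the costalk and stalk of $\cF^\beta$ have rank one.\qed

\subsection{Proof of Theorem~\ref{main}(4)}
Filter $\Delta_\phi=\bigoplus H^*(s_\phi^!P)\otimes L_P$ by the cohomological degree of the first factor. This is a filtration by submodules, and the graded pieces are sums of the modules $L_P$. The same applies to $\nabla_\phi$.

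Fix $P$, and let $\phi$ be a very general point of its support, say $\phi\in\oZ^\beta$. Let $m$ be the dimension of the support. Every summand $P'$ whose support contains $\phi$ has either the same support or a larger one. In the first case its costalk at $\phi$ is in degree $m$ and its stalk in degree $-m$. In the second case they lie in degrees $>m$ and $<-m$. Hence $L_P$ is both a quotient of $\Delta_\phi$ and a submodule of $\nabla_\phi$. By (3),
\begin{equation}\label{simple}
L_P\cong L(\lambda-\rho-\beta)\otimes L_P^\beta .
\end{equation}

Apply the filtration to $\Delta_0=M(\lambda-\rho)$. By \eqref{simple}, the multiplicity of $L(\lambda-\rho-\beta)$ is $\sum\dim H^*(s^!P)\cdot\dim L_P^\beta$. The sum runs over the $P$ whose generic point lies in $\oZ^\beta$. This is $\dim H^*(s^!\mathcal P_x^\beta)$.\qed

\section{Affine case}\label{aff}

Let $\fg$ be the Langlands dual of an untwisted affine Lie algebra. Let $Z^\alpha_\aff$ be the affine zastava space of \cite{BFG}, which is the one used in \cite{BFN}. We need the following facts from \cite[Parts III, IV]{BFG}.
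\begin{itemize}
\item $Z^\alpha_\aff$ is an irreducible affine variety that factorizes over $\BA^\alpha$, with fibres of dimension at most $|\alpha|$.
\item Its points are based maps to the Kashiwara flag scheme, together with coloured defects on the horizontal line of $\BA^2$ and point defects off that line. The based maps form a smooth open subset.
\item The locus with a defect on the horizontal line is the support of a Cartier divisor.
\end{itemize}

\begin{Proposition}
$Z^\alpha$ is the normalization of $Z^\alpha_\aff$, compatibly with the torus actions and with adding defects.
\end{Proposition}

\begin{proof}
We argue as in \cite[\S3]{BFN2}. On $Z^\alpha_\aff$ the two highest Pl\"ucker coordinates $Q_i,R_i$ define generic coordinates $w_p,u_p$. Factorization is the identity in these coordinates, by the reduction to $SL(2)$ in \cite[Theorem~1.6(3)]{BDF}. In both varieties, the locus where more than one pair of the $w_p$ collide has codimension at least $2$. A normal affine variety is determined by the complement of such a locus. So it suffices to treat $|\alpha|=2$.

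For $\alpha=2\alpha_i$ both spaces are $\BA^4$. For $\alpha=\alpha_i+\alpha_j$, our ring is spanned over $\CC[w_i,w_j]$ by the elements
\[
u_i^mu_j^n(w_i-w_j)^{-\min(m|a_{ij}|,\,n|a_{ji}|)}.
\]
When $\{i,j\}$ is of finite type, this is the ring found in \cite[\S5]{BDF} and \cite[\S3, Appendix~A]{NW}. In type $A_1^{(1)}$ it is the ring of the hypersurface $u_0u_1=t(w_0-w_1)^2$, as in \cite[\S2.8]{FR}. The compatibilities hold generically, hence everywhere.
\end{proof}

The normalization map is finite and birational, so it pushes $\cF^\alpha$ forward to $\IC(Z^\alpha_\aff)$. The torus $\TT_\aff$ of \cite{BFN} is isogenous to the subtorus of $\TT$ given by $[\mathsf d]=0$. Pushing $\iota$ forward and restricting the equivariance defines $\iota_\aff$. It is injective by Lemma~\ref{faith}. This proves the first assertion of Theorem~\ref{affine}.

Suppose the level of $\lambda$ is not critical. Then $\TT_x$ fixes only the origin of $\BA^2$. The preimage of the Cartier boundary is $\partial Z^\beta$, so the fixed points of $\oZ^\beta$ are based maps, hence smooth points. Thus all $\Delta_\phi$ are Verma modules and all $\nabla_\phi$ are dual Verma modules. The sheaves $P$ are the IC sheaves, with trivial coefficients, of the closures of the components of the varieties $(\oZ^\beta)^{\TT_x}$. By \eqref{simple}, every $L_P$ is simple. For rational $\lambda$ these varieties are described in terms of Schubert cells in \cite[\S7]{BFN}. This supplies the representation-theoretic part of the programme outlined there.

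\section{Twisted zastava}\label{tw}

\subsection{The setup}
Let $\fg$ be simply-laced untwisted affine. Let $\sigma$ be a diagram automorphism of order $\ell\in\{2,3\}$ that fixes the affine node and has no edge inside an orbit. The fixed subalgebra $\fg^\sigma$ is the algebra $\fg^\vee_{\aff,\varsigma}$ of \cite[\S8]{BFN}. Its Chevalley generators are the sums over orbits. Its root lattice is $\bar\Lambda=\Lambda/(1-\sigma)\Lambda$, and we write $\theta\mapsto\bar\theta$ for the projection.

Let $\zeta$ be a primitive $\ell$-th root of unity. Let $\varsigma$ act on $Z$ by $(i,w,u)\mapsto(\sigma i,\zeta w,\zeta u)$. For $\alpha=\bar\theta$ with $\theta\in\Lambda_+$, consider the $\varsigma$-fixed points of $Z^{\sum_k\sigma^k\theta}$ at which the $w_p$ are distinct and nonzero. Their closure $Y^\alpha$ is irreducible of dimension $2|\alpha|$. Put $\cG^\alpha=\IC(Y^\alpha)$ and $\cG=\bigoplus\cG^\alpha$. From now on $\TT$ denotes the identity component of $T^\sigma\times\CC^\times$.

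In \cite{BFN}, $Z^\alpha_{\aff,\varsigma}$ is the closure of the set of all $\varsigma$-fixed based maps of this degree. We check that $Y^\alpha$ is finite and birational over it. The fixed maps form a smooth variety. For such a map $\phi$, the point $\phi(0)$ lies in a Schubert cell of finite codimension, indexed by some $y=\sigma(y)$. If $y\ne e$, an entire orbit of commuting simple reflections shortens $y$. The diagonal one-parameter subgroup in the corresponding root subgroups of the stabilizer of the base point commutes with $\varsigma$. It moves $\phi(0)$ into a larger cell. So every component meets $\{0\notin\pi\}$. There the generic points above are dense, by factorization.

It therefore suffices to construct an injective homomorphism $U_\hbar(\fg^\sigma)\to\Ext^*_\TT(\cG,\cG)$.

\subsection{Local operators}
Adding the defect $\sum_k\sigma^k\theta\cdot\zeta^kz$ gives finite maps $Y^\alpha\times C\to Y^{\alpha+\bar\theta}$. We use them to form spaces over $C$ and $C^2$ as in Section~\ref{act}. Factorization gives \'etale charts $(Y^\alpha\times Z^\eta)_\disj\to Y^{\alpha+\bar\eta}$. Here the $\ell$ rotations of the second divisor are required to avoid each other and the first divisor.

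The proofs of Lemmas~\ref{low}(1) and~\ref{ext} apply without change, with $U=\{z\ne0,\ z\notin\pi\}$. They attach to each $\xi\in\fg_{-\theta}=\fP_\theta$, $\theta\ne0$, a unique family $\xi_Y$ over $C$ with two properties. It equals $1\boxtimes\xi$ on charts where $z$ belongs to the second factor. It equals $\xi_Y\boxtimes1$ on charts where $z$ belongs to the first. By uniqueness, $\xi_Y$ at $z$ is $(\sigma\xi)_Y$ at $\zeta z$. So we may define
\[
\iota\Big(\sum_k\sigma^k\xi\Big)=\xi_Y|_{z=0}.
\]
For $h\in\fh^\sigma$ put $\iota(h)=[h]/\ell-\hbar\langle h,\rho+\alpha\rangle$ on $\cG^\alpha$. Here $\rho$ is now the Weyl vector of $\fg^\sigma$.

Let $\xi\in\fP_\theta$ and $\xi'\in\fP_{\theta'}$, and form the commutator $\kappa$ over $C^2$. As in Proposition~\ref{comm}, it vanishes off the lines $z_1=\zeta^kz_2$. Over $C^2\setminus0$ it is the sum of the Gysin images of unique classes $c_k$ on these lines. On charts, $c_k$ is the class computed in that proposition for $\xi$ and $\sigma^k\xi'$.

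If $\theta+\sigma^k\theta'\ne0$, then $c_k=[\xi,\sigma^k\xi']_Y$ by (S1). Otherwise $c_k$ is a scalar, by the proof of Lemma~\ref{low}(3). That proof works over $C\setminus0$, because direct image under a quasi-finite map is left $t$-exact. In both cases $c_k$ extends to $C$.

Subtracting the Gysin images of the extensions from $\kappa$ leaves a class supported over $0\in C^2$. It comes from some $c'\in\Hom(\cG^\alpha,\cG^{\alpha+\bar\theta+\bar\theta'})$. Therefore, at $z=0$,
\[
[\xi_Y,\xi'_Y]=\hbar\sum_kc_k+\hbar^2c'.
\]
If $\bar\theta+\bar\theta'\ne0$, then $c'=0$, and this is the relation \eqref{rel} for $\fg^\sigma$. If $\bar\theta+\bar\theta'=0$, each $\theta+\sigma^k\theta'$ is zero or mixed. So the commutator is a scalar on each $\cG^\alpha$.

\subsection{End of the proof of Theorem~\ref{affine}}
It remains to identify these scalars. Let $V_Y$ be the localization of the free $S$-module $\bigoplus H^*_\TT(Y^\alpha,\cG^\alpha)$. Now let $e_i,f_i,h_i,\alpha_i$ refer to $\fg^\sigma$. Let $\gamma(\alpha)$ be the scalar $[\iota e_i,\iota f_i]-\hbar\,\iota(h_i)$ on $\cG^\alpha$.

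For $j\ne i$, the relations of nonzero weight give
\[
[[\iota e_i,\iota f_i],\iota e_j]=[[\iota e_i,\iota e_j],\iota f_i]=\hbar^2\iota([h_i,e_j]).
\]
As before, $\iota e_j$ is nonzero on each $V_Y^{\alpha+\alpha_j}$. Hence $\gamma(\alpha+\alpha_j)=\gamma(\alpha)$.

If $i$ is a free orbit, $Y^{n\alpha_i}$ is an untwisted rank one zastava space. So $\gamma(n\alpha_i)=0$ by Lemma~\ref{chev}. If $i$ is a fixed node, then $Y^{n\alpha_i}=\BA^{2n}$ consists of the pairs $Q_i,R_i$ of polynomials in $z^\ell$. Its normal weights in $Y^{(n+1)\alpha_i}$ are $\ell(n+1)\hbar$ and $\ell(n+1)\hbar-[h_i]$. The classes $\iota f_i$ and $-\iota e_i$ are $1/\ell$ times the Gysin and restriction maps. So on $\cG^{n\alpha_i}$,
\[
\iota e_i\,\iota f_i=(n+1)\hbar\,([h_i]/\ell-(n+1)\hbar).
\]
Again $\gamma(n\alpha_i)=0$. Thus $\gamma=0$.

All Chevalley relations now hold. Together with the relations of nonzero weight, they show that $\hbar^{-1}\iota$ is a representation of $\fg^\sigma$ on $V_Y$. Each remaining relation \eqref{rel} compares two scalars on $\cG^\alpha$. They agree on $V_Y^\alpha\ne0$, so they are equal.

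Finally, $V_Y^0$ generates a highest weight module with generic highest weight. This remains so, within a hyperplane $\mathsf d=\mathrm{const}$, after passing to $\TT_\aff$. That module is the Verma module by \cite{KK}. Lemma~\ref{faith} gives injectivity.\qed

\end{document}
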